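\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{step}{Step}

\newcommand\Out{\mathsf{Out}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Z{\mathbb Z}
\newcommand\CC{\mathbb C}
\newcommand\KK{\mathbb K}
\newcommand\LL{\mathbb L}
\newcommand\IA{\mathrm{IA}_n(\Z/3)}
\newcommand\F{\mathcal F}
\newcommand\h{\mathcal H}
\newcommand\D{\mathcal D}
\newcommand\FS{\mathcal{FS}}
\newcommand\PGF{\mathrm{PG}^{\F}}
\newcommand\bdy\partial
\DeclareMathOperator\trdeg{trdeg}
\DeclareMathOperator\tr{tr}

\title{A uniform relative Kolchin theorem for $\Out(F_n)$}
\author{Claude}
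\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The relative Kolchin theorem of Handel and Mosher produces an invariant filtration by one-edge extensions for a subgroup of $\Out(F_n)$, provided that every element grows polynomially relative to a free factor system. We prove that it suffices to test the positive words of length at most $N$ in an arbitrary generating set, where $N$ depends only on $n$. This follows from a uniform Berger--Wang formula and a gap theorem for joint stretch factors. As an application, the finitely generated subgroups of $\Out(F_n)$ that are not virtually abelian have uniform exponential growth, with a bound depending only on~$n$.
\end{abstract}

\section{Introduction}

Bestvina, Feighn and Handel \cite{BFH2} showed that a finitely generated subgroup of $\Out(F_n)$ consisting of polynomially growing elements is virtually triangular. Handel and Mosher \cite{HM} extended this to growth measured relative to a proper free factor system $\F$, possibly empty. Write $\Out(F_n;\F)$ for the stabilizer of $\F$, and $\PGF$ for the set of its elements that grow polynomially relative to $\F$. Write $\IA$ for the kernel of $\Out(F_n)\to\mathrm{GL}_n(\Z/3)$. We assume $n\ge2$ throughout.

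\begin{theorem*}[Handel--Mosher]
If $\h<\IA$ is finitely generated and $\h\subset\PGF$, then every maximal $\h$-invariant filtration $\F=\F_0\sqsubset\cdots\sqsubset\F_k=\{[F_n]\}$ by free factor systems proceeds by one-edge extensions.
\end{theorem*}

Guirardel and Horbez \cite{GH} later removed finite generation. In both results the growth hypothesis is imposed on the entire group. Given generators of a group for which the conclusion fails, neither result says how long a word must be before exponential growth appears.

We bound this length in terms of the rank alone. For a subset $S$ of a group, let $S^k$ be the set of products of $k$ elements of $S$, and let $S^{\le k}=S^0\cup\dots\cup S^k$. Inverses are not used in these products.

\begin{theorem}[The uniform relative Kolchin theorem]\label{ThmMain}
There is an integer $N=N(n)\le n^{O(n^2)}$ with the following property. Let $\F$ be a proper free factor system, let $S$ be any subset of $\Out(F_n;\F)$, and let $\h=\langle S\rangle$. The following are equivalent:
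\begin{enumerate}
\item $S^{\le N}\subset\PGF$.
\item $\h\subset\PGF$.
\item Every maximal filtration from $\F$ to $\{[F_n]\}$ by $(\h\cap\IA)$-invariant free factor systems proceeds by one-edge extensions.
\end{enumerate}
\end{theorem}

The new implication is (1)$\Rightarrow$(2). To our knowledge it was not known even for $\F=\emptyset$ and $|S|=2$. One must have $N(n)\ge n$. Indeed, every proper subset of the $n$ transvections $x_i\mapsto x_ix_{i+1}$, $i\in\Z/n$, generates a triangular group, whereas their product grows exponentially on homology.

\subsection*{Joint stretch factors}
Let $\ell$ be the length of conjugacy classes relative to $\F$ (Section~\ref{SecPrelim}). For $\phi\in\Out(F_n;\F)$ and a finite nonempty $S\subset\Out(F_n;\F)$, put
\[
\|\phi\|=\sup_{\ell(c)>0}\frac{\ell(\phi c)}{\ell(c)},\qquad
\rho(S)=\lim_{k\to\infty}\max_{u\in S^k}\|u\|^{1/k},\qquad
\lambda(\phi)=\rho(\{\phi\}).
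\]
Then $1\le\lambda(u)^{1/k}\le\rho(S)$ for $u\in S^k$. Theorem~\ref{ThmMain} has the following quantitative form.

\begin{theorem}\label{ThmJoint}
There is $\epsilon(n)>0$, and for each $0<a<1$ there is an integer $M(n,a)$, such that the following hold for all $\F$ and all finite nonempty $S\subset\Out(F_n;\F)$.
\begin{enumerate}
\item There exist $1\le k\le M(n,a)$ and $u\in S^k$ with $\lambda(u)^{1/k}\ge a\,\rho(S)$.
\item Either $\rho(S)\ge1+\epsilon(n)$, or else $\rho(S)=1$ and $\langle S\rangle\subset\PGF$.
\end{enumerate}
\end{theorem}

For matrices, the analogue of (1) is Bochi's uniform version \cite{Bo} of the Berger--Wang formula \cite{BW}. Breuillard and Fujiwara \cite{BrF} proposed the study of such formulas in outer space, which is the case $\F=\emptyset$.

\subsection*{Uniform exponential growth}

\begin{theorem}\label{ThmGrowth}
There is $R=R(n)$ such that if $S\subset\Out(F_n)$ is finite and $\langle S\rangle$ is not virtually abelian, then two elements of $(S\cup S^{-1})^{\le R}$ freely generate a free semigroup. In particular the growth rate of $\langle S\rangle$ with respect to $S$ is at least $2^{1/R}$.
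\end{theorem}

We do not determine the optimal $N(n)$. We also do not prove that short words can be chosen fully irreducible, or that the semigroup in Theorem~\ref{ThmGrowth} can be replaced by a free group.

\paragraph{Connections with earlier work.}
Our models are Mangahas's theorems on uniform growth and short pseudo-Anosov words in mapping class groups \cite{Ma1,Ma2}. The group $\Out(F_n)$ itself has uniform exponential growth \cite{AAS}. For two Dehn twists in $\Out(F_n)$, Bering proved uniform independence and gave a criterion for polynomial growth of the group that they generate \cite{Be1,Be2}. Guerch \cite{Gu1} found in each subgroup an element that detects all of its exponential growth, without a bound on word length.

Our proof does not use the bouncing sequences of \cite{BFH2,HM}. For Theorem~\ref{ThmJoint}(1) we measure length by degrees of trace functions, an idea found in \cite{CS,Ha}. The key inequality, Lemma~\ref{LemExchange}, is a form of Siu's inequality, which was applied to degree growth in \cite{Da,Xi}. Related Pl\"ucker triangle inequalities appear in \cite{BHKL}. For Theorem~\ref{ThmJoint}(2) we use uncrossing in the manner of Dunwoody \cite{Du2}. That argument is guided by the circular structure of nearly minimum cuts in finite graphs \cite{Ben} and by the theory of line patterns \cite{CM}.

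\paragraph{Description of the contents.}
Section~\ref{SecPrelim} collects background. Section~\ref{SecReduction} reduces Theorems~\ref{ThmMain} and~\ref{ThmJoint} to two propositions. The first is proved in Sections~\ref{SecDegrees} and~\ref{SecShort}, and the second, independently, in Sections~\ref{SecWeights} and~\ref{SecGap}. Section~\ref{SecGrowth} proves Theorem~\ref{ThmGrowth}.

\section{Preliminaries}\label{SecPrelim}

\subsection{Relative length}
Write $F_n=A_1*\cdots*A_k*\langle x_1\rangle*\cdots*\langle x_r\rangle$ with $\F=\{[A_1],\dots,[A_k]\}$. An element or subgroup is \emph{peripheral} if it is conjugate into some $A_i$. A \emph{free splitting} is a minimal nontrivial simplicial $F_n$-tree $T$ with trivial edge stabilizers, with no valence two vertices, and in which peripheral subgroups are elliptic. Its vertex stabilizers are denoted $G_v$, and the nontrivial ones form a proper free factor system $\F(T)\sqsupset\F$. If $\F(T)=\F$ then $T$ is a \emph{Grushko tree}.

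For peripheral $c$ set $\ell(c)=0$. Otherwise, write $c$ in cyclically reduced form, and let $\ell(c)$ count $2$ for each syllable from an $A_i$ and $1$ for each letter $x_j^{\pm1}$. This is translation length in a metric Grushko tree. That tree has an equivariant Lipschitz map to any $F_n$-tree in which peripheral subgroups are elliptic, so translation length in any such tree is $O(\ell)$. By definition, $\phi\in\PGF$ if $j\mapsto\ell(\phi^jc)$ is polynomially bounded for each $c$. We write $f\asymp g$ if each of $f,g$ is at most a constant multiple of the other.

\subsection{Free factor systems}
Chains of free factor systems have bounded length. Each collection of conjugacy classes is carried by a smallest free factor system, its \emph{support} \cite[Section 2.6]{BFH1}. An extension $\F'\sqsubset\F''$ is \emph{one-edge} if it is realized by two subgraphs of a marked graph that differ by one edge. In particular, $\F\sqsubset\{[F_n]\}$ is one-edge exactly when some Grushko tree has one orbit of edges. A subgroup of $\Out(F_n;\F)$ is \emph{irreducible rel $\F$} if it preserves no free factor system strictly between $\F$ and $\{[F_n]\}$.

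\begin{fact}[{\cite[Theorem 3.1 and Lemma 4.2]{HM}}]\label{FactPeriodic}
An element of $\IA$ fixes each of its periodic free factor systems, each component of such a system, and each of its attracting laminations.
\end{fact}

The next fact is \cite[Theorem 1]{GH} combined with Fact~\ref{FactPeriodic}. We need it only when $S$ is infinite.

\begin{fact}\label{FactGH}
If $\h<\IA$ is irreducible rel $\F$ and $\F\sqsubset\{[F_n]\}$ is not one-edge, then some cyclic subgroup of $\h$ is irreducible rel $\F$.
\end{fact}

\subsection{Cuts}
The \emph{sides} of $A\subset\bdy F_n$ are $A$ and its complement $A^c$. We say that $A$ \emph{splits} a set if both sides meet that set. A \emph{cut} is a nonempty proper clopen subset of $\bdy F_n$ that splits no translate of any $\bdy A_i$. Its \emph{orbit} consists of the $F_n$-translates of both sides. The group $\Out(F_n;\F)$ permutes the countable set of orbits.

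The four intersections of a side of $A$ with a side of $A'$ are their \emph{corners}. Two cuts \emph{cross} if all four corners are nonempty, and are \emph{nested} otherwise. A cut is \emph{embedded} if it is nested with all its translates. An oriented edge $e$ of a free splitting $T$ determines the cut $H_e$ of boundary points lying beyond $e$. These are the \emph{cuts of $T$}. For each vertex $v$, the boundary $\bdy F_n$ is the disjoint union of $\bdy G_v$ and the sets $H_e$ with $e$ starting at $v$.

\begin{fact}[Dunwoody's tree construction \cite{Du1}]\label{FactTree}
A nonempty finite union of orbits of cuts is the set of cuts of a free splitting if and only if its members are pairwise nested. In that case there are at most $3n-3$ orbits.
\end{fact}

If $T$ is a Grushko tree, then two points separated by no $H_e$ lie in a common $\bdy G_v$. By compactness, each cut $A$ is therefore a finite Boolean combination of cuts of $T$. Hence there is a minimal nonempty finite subtree such that $H_e$ lies in one side of $A$ for every edge $e$ leaving the subtree. We call it a \emph{hull} of $A$. By minimality, its edges are exactly those whose cuts cross $A$. Taking $\F=\emptyset$, the same applies to a Cayley tree.

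\section{Reducing Theorems \ref{ThmMain} and \ref{ThmJoint} to Propositions \ref{PropShort}, \ref{PropGap}}\label{SecReduction}

The first proposition handles sets with large joint stretch factor.

\begin{prop}\label{PropShort}
There is $M=M(n)\le2^{O(n^2)}$ such that the following hold for every $\F$.
\begin{enumerate}
\item There are finitely many conjugacy classes $b_i$ such that $\|\phi\|\asymp\max_i\ell(\phi b_i)$ on $\Out(F_n;\F)$. In particular $\lambda(\phi)=1$ for $\phi\in\PGF$.
\item For each finite nonempty $S\subset\Out(F_n;\F)$ there exist $1\le k\le M$ and $u\in S^k$ with $\lambda(u)^{1/k}\ge e^{-M}\rho(S)$.
\end{enumerate}
\end{prop}

The second handles sets with joint stretch factor close to $1$.

\begin{prop}\label{PropGap}
There is $\epsilon_0=\epsilon_0(n)\ge n^{-O(n^2)}$, nonincreasing in $n$, with the following property. If $S\subset\IA$ is finite, $\langle S\rangle$ is irreducible rel $\F$, and $\rho(S)<1+\epsilon_0$, then $\F\sqsubset\{[F_n]\}$ is a one-edge extension.
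\end{prop}

\begin{proof}[Proof of Theorems \ref{ThmMain} and \ref{ThmJoint}]
Apply Proposition~\ref{PropShort}(2) to $S^j$. Since $\rho(S^j)=\rho(S)^j$, we obtain $k\le jM$ and $u\in S^k$ with
\begin{equation}\label{EqBW}
\lambda(u)^{1/k}\ge e^{-M/j}\rho(S).
\end{equation}
This proves Theorem~\ref{ThmJoint}(1). In the rest of the proof, items (1)--(3) are those of Theorem~\ref{ThmMain}.

Let $\h_0=\h\cap\IA$, and consider a step $\F'\sqsubset\F''$ of a filtration as in item (3). By Fact~\ref{FactPeriodic} and maximality, exactly one component $[A]$ of $\F''$ is not a component of $\F'$. If $A$ has rank one then the step is one-edge. Otherwise the restriction of $\h_0$ to $A$ acts trivially on $H_1(A;\Z/3)$ and is irreducible rel $\F'|A$. Length in $A$ relative to $\F'|A$ is $O(\ell)$. So, by Proposition~\ref{PropShort}(1), passing to $(A,\F'|A)$ does not increase $\rho$.

Put $q=3^{n^2}$ and define $\epsilon$ by $(1+\epsilon)^{2q}=1+\epsilon_0$. We claim that item (3) holds if $S$ is finite and $\rho(S)<1+\epsilon$. The directed Schreier graph of $\h_0$ in $\h$ is strongly connected and has at most $q$ vertices. For each vertex $v$, choose directed paths $\alpha_v$ from the base vertex to $v$ and $\beta_v$ back, both of length less than $q$. The loops $\alpha_v\beta_v$ and $\alpha_vs\beta_{vs}$ give a generating set $S_0\subset S^{\le2q}$ of $\h_0$. Since $\rho(S_0)\le\rho(S)^{2q}<1+\epsilon_0$, Proposition~\ref{PropGap} applies to each restriction above. This proves the claim.

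Item (2) implies item (3). Otherwise Fact~\ref{FactGH} gives an element of $\h_0$ whose restriction to some $A$ generates a group irreducible rel $\F'|A$, for a step that is not one-edge. This restriction has $\lambda=1$, contrary to Proposition~\ref{PropGap}.

That item (3) implies item (2) is standard. A power of any $\phi\in\h$ has a relative train track representative realizing the filtration. A one-edge extension contains no exponentially growing stratum \cite[Corollary 3.2.2]{BFH1}, so $\phi\in\PGF$ by \cite[Lemma 2.1]{HM}. Together with the claim and \eqref{EqBW}, this proves Theorem~\ref{ThmJoint}(2).

Finally, let $j$ be least with $e^{M/j}<1+\epsilon$, and put $N=jM\le n^{O(n^2)}$. If item (1) holds, then \eqref{EqBW} gives $\rho(S')<1+\epsilon$ for every finite nonempty $S'\subset S$. Hence each $\langle S'\rangle$ lies in $\PGF$, and so does $\h$.
\end{proof}

\section{Degrees of trace fields}\label{SecDegrees}

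This section constructs an $\Out(F_n;\F)$-invariant substitute for the absolute value of a determinant.

\subsection{The exchange inequality}
Let $\mathcal R=\mathrm{Hom}(F_n,\SL_2\CC)$, and let $t_c\in\CC(\mathcal R)$ be the trace function of $c\in F_n$. Let $\LL$ be the field generated over $\CC$ by all the $t_c$, and let $\KK$ be the subfield generated over $\CC$ by those with $c$ peripheral. The rule $\phi t_c=t_{\phi c}$ defines an action of $\Out(F_n;\F)$ on $\LL$ preserving $\KK$. The extension $\LL/\KK$ is finitely generated, of transcendence degree $d\le3n$. The proof of Lemma~\ref{LemLength} will show that $d\ge1$.

For a $d$-tuple $B$ in $\LL$, let $\deg B=[\LL:\KK(B)]$ if this is finite, and let $\deg B=0$ otherwise. Put $\Delta(B)=\sqrt{\deg B}$. Let $B[i\to x]$ denote $B$ with its $i$th entry replaced by $x$.

\begin{lemma}\label{LemExchange}
For every $d$-tuple $B=(y_1,\dots,y_d)$, every $(d-1)$-tuple $Z$ and every $x$ in $\LL$,
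\[
\Delta(B)\,\Delta(x,Z)\le\sum_{i=1}^d\Delta(B[i\to x])\,\Delta(y_i,Z).
\]
\end{lemma}

\begin{proof}
We may assume that the left side is positive. Then $\LL/\KK(Z)$ is a function field in one variable, and $h(y)=\deg(y,Z)$ is the degree of the pole divisor of $y$.

The ideal of relations over $\KK$ among $x,y_1,\dots,y_d$ is generated by one irreducible polynomial. Let $\delta_0,\delta_1,\dots,\delta_d$ be its degrees in the respective variables, and let $e=[\LL:\KK(x,B)]$. By Gauss's lemma, $\deg B=e\delta_0$ and $\deg B[i\to x]=e\delta_i$.

Take positive reals $n_i$ with $\sum\delta_i/n_i<\delta_0$. For a large integer $k$ put $N_i=\lceil kn_i\rceil$. Let $V_j$ be the $\KK$-span of the monomials of degree less than $j$ in $x$ and less than $N_i$ in each $y_i$. Then $\dim V_{\delta_0}=\delta_0\prod N_i$, and
\[
\dim V_{\delta_0+k}=(\delta_0+k)\prod N_i-k\prod(N_i-\delta_i)
\le\Bigl(\delta_0+k\sum\frac{\delta_i}{N_i}\Bigr)\prod N_i<2\dim V_{\delta_0}.
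\]
Thus $V_{\delta_0}\cap x^kV_{\delta_0}\ne0$, so $x^k$ is a ratio of two elements of $V_{\delta_0}$. The poles of both are bounded by one effective divisor of degree $\delta_0h(x)+\sum N_ih(y_i)$. Hence $kh(x)$ is at most this number. Letting $k\to\infty$ gives $h(x)\le\sum n_ih(y_i)$.

Given $\alpha_i>\delta_i$ and $\beta_i>h(y_i)$, we may take $n_i=\delta_0^{-1}\sqrt{\alpha_i/\beta_i}\sum_j\sqrt{\alpha_j\beta_j}$. Letting $\alpha_i\to\delta_i$ and $\beta_i\to h(y_i)$ yields $\sqrt{\delta_0h(x)}\le\sum\sqrt{\delta_ih(y_i)}$. Multiply by $\sqrt e$.
\end{proof}

\subsection{Degree versus length}

\begin{lemma}\label{LemLength}
For each $(d-1)$-tuple $Z$ we have $\deg(t_c,Z)=O(\ell(c))$. For some $Z$ we have $\deg(t_c,Z)\asymp\ell(c)$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is algebraically independent over $\KK$. Then $\deg(t_c,Z)$ is the sum of $\deg(v)\max(0,-v(t_c))$ over the places $v$ of $\LL/\KK(Z)$. The ring generated by the traces is finitely generated \cite[Proposition 1.4.1]{CS}, so only finitely many places ever contribute. Extend such a place to a discrete valuation of $\CC(\mathcal R)$. Up to a constant factor, $\max(0,-v(t_c))$ is the translation length of $c$ on the Bruhat--Tits tree. Each $A_i$ is finitely generated and consists of elliptic elements, so it fixes a point \cite{Se}. This proves the upper bound.

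For the lower bound, let $\Omega$ be the function field of $\mathcal R\times\SL_2^{k+r}$, with generic point $(\sigma,g_1,\dots,g_k,q_1,\dots,q_r)$. Put $D=\mathrm{diag}(t,t^{-1})$, and define a representation over $\Omega(t)$ by
\[
\sigma_t(a)=g_iD\sigma(a)D^{-1}g_i^{-1}\quad(a\in A_i),\qquad \sigma_t(x_j)=\sigma(x_j)Dq_j.
\]
It specializes to $\sigma$, so it defines an embedding $\LL\subset\Omega(t)$. Under this embedding $\KK\subset\Omega$.

For $1\ne a\in A_i$ the upper right entry of $\sigma(a)$ is nonzero. Thus $\sigma_t(a)$ has degree $2$ in $t$, and its leading coefficient has image and kernel both spanned by $g_ie_1$. The matrix $\sigma_t(x_j)$ has degree $1$, and its leading coefficient has image spanned by $\sigma(x_j)e_1$ and kernel spanned by $q_j^{-1}e_2$. For $x_j^{-1}$ these two lines are exchanged. The $k+2r$ lines just listed are distinct. So in a cyclically reduced nonperipheral word $c$, the kernel of each leading coefficient differs from the image of the next. The product of these rank one matrices has nonzero trace, and therefore $\deg_t\tr\sigma_t(c)=\ell(c)$.

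The valuation $v=-\deg_t$ is thus nontrivial on $\LL$ and trivial on $\KK$, so $d\ge1$. Let $\kappa\subset\Omega$ be its residue field on $\LL$. Elements with algebraically independent residues are algebraically independent. Hence $\trdeg(\Omega/\kappa)\le\trdeg(\Omega(t)/\LL)$, which gives $\trdeg(\kappa/\KK)\ge d-1$. Choose $Z$ in $\LL$ with algebraically independent residues over $\KK$. Then $v$ is a positive multiple of a place of $\LL/\KK(Z)$, and this place alone gives the lower bound.
\end{proof}

\subsection{Gauges}
We adjoin formal positive scalars. Let $E=(0,\infty)\times\LL$, identify $x$ with $(1,x)$, and put $a\cdot(a',x)=(aa',x)$. Extend $\Delta$ to $E^d$ so that it is homogeneous of degree one in each variable. A \emph{basis} is a $d$-tuple with $\Delta>0$.

\begin{definition}
A \emph{gauge} is a function $p\colon E\to[0,\infty)$, homogeneous of degree one, such that
\[
\Delta(B)\,p(x)\le\sum_i\Delta(B[i\to x])\,p(y_i)
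\]
for all $x$ and all bases $B=(y_i)$. For $Y\subset E$ write $p(Y)=\sup_Yp$.
\end{definition}

Gauges are preserved by sums, by scaling, and by precomposition with $\Out(F_n;\F)$. By Lemma~\ref{LemExchange} each $\Delta(\cdot,Z)$ is a gauge. Hence so is
\[
|x|_B=\sum_i\Delta(B[i\to x])/\Delta(B),
\]
and every gauge satisfies
\begin{equation}\label{EqGauge}
p(x)\le|x|_B\,p(B).
\end{equation}

Fix a basis of traces $B_0=(t_{b_1},\dots,t_{b_d})$ and write $|x|_0=|x|_{B_0}$. Lemma~\ref{LemLength} and \eqref{EqGauge} give $|t_c|_0\asymp\sqrt{\ell(c)}$. Applying \eqref{EqGauge} to the gauge $x\mapsto|\phi x|_0$ now gives
\begin{equation}\label{EqNorm}
\|\phi\|\asymp\max_i\ell(\phi b_i)\asymp|\phi B_0|_0^2.
\end{equation}

\section{Finding short words: Proof of Proposition \ref{PropShort}}\label{SecShort}

Item (1) of the proposition is \eqref{EqNorm}. For item (2) we imitate the use of extremal norms for sets of matrices.

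\paragraph{Standing notation.}
Put $\theta=2\sqrt{\rho(S)}$. In this section a word $u$ of length $|u|$ in the alphabet $S$ acts on $E$ as its outer automorphism followed by the scalar $\theta^{-|u|}$. Let $X=\bigcup_uuB_0$, the union over all words including the empty one. By \eqref{EqNorm}, $|uB_0|_0\to0$ as $|u|\to\infty$. So by \eqref{EqGauge} we have $p(X)\asymp p(B_0)$, uniformly over all gauges $p$. Define
\[
[u]=\sup\{p(uX): p\text{ is a gauge and }p(X)\le1\}.
\]
Then $[u]\le1$ and $[uu']\le[u][u']$. In particular $[u']\ge[u]$ whenever $u'$ is a subword of $u$. By \eqref{EqGauge} and \eqref{EqNorm},
\[
[u]\asymp|uB_0|_0\asymp\theta^{-|u|}\sqrt{\|u\|}.
\]
For a finite set of words $W$, put $[W]=\max_{u\in W}[u]$ and $r(W)=\lim_k[W^k]^{1/k}=\inf_k[W^k]^{1/k}$. Thus
\[
r(S)=\tfrac12,\qquad r(\{u\})=\theta^{-|u|}\sqrt{\lambda(u)}.
\]
Finally, put $D=2^d$ and $f(\gamma)=(\gamma/4d^2)^D$.

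\begin{lemma}\label{LemChain}
Let $U_0,\dots,U_d$ and $W_0,\dots,W_{d-1}$ be finite sets of words. Suppose that $U_{j+1}=W_jU_j$ and that each word of $W_j$ begins with a word of $U_j$. If $[U_d]\ge\gamma>0$, then $r(W_j)\ge f(\gamma)$ for some $j$.
\end{lemma}

\begin{proof}
Put $Y_{-1}=X$ and $Y_j=U_jX$. Then $Y_{j+1}=W_jY_j\subset W_jX\subset Y_j$. Choose a gauge $p$ with $p(X)\le1$ and $p(Y_d)\ge\gamma/2$. Define increasing scalars $a_{-1},\dots,a_d$ by $a_d=1$ and $a_{j-1}=(\gamma/4d^2)a_j^2$. Let $Y=\bigcup_{i=-1}^da_i\cdot Y_i$.

By \eqref{EqGauge} in each variable, $\Delta(y_1,\dots,y_d)\le\Delta(B_0)\prod|y_i|_0$. Only finitely many elements of $Y$ have $|y|_0$ above any given positive number. So $\Delta$ attains its maximum on $Y^d$ at some basis $B$. Then $|y|_B\le d$ for all $y\in Y$.

Since $B$ has only $d$ entries, there is $0\le j\le d$ with $B\subset\bigcup_{i\ne j}a_i\cdot Y_i$. Put $C=d/a_j$. By \eqref{EqGauge}, every gauge $q$ satisfies
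\[
q(Y_j)\le C\,q(B)\le\max\Bigl(\frac{\gamma}{4C}\,q(X),\ C\,q(Y_{j+1})\Bigr),
\]
where the last term is absent if $j=d$. Taking $q=p$ shows that $j<d$.

Put $z_{-1}=1$ and $z_k=p(W_j^kY_j)$. Taking $q=p\circ u$ with $u\in W_j^k$, and using $W_jX\subset Y_j$, gives
\[
z_k\le\max\Bigl(\frac{\gamma}{4C}\,z_{k-1},\ C\,z_{k+1}\Bigr)\qquad(k\ge0).
\]
Since $z_0\ge\gamma/2$, induction shows that $z_k$ always exceeds the first term, and so $z_{k+1}\ge z_k/C$. As $z_k\le[W_j^k]$, we conclude that $r(W_j)\ge1/C\ge a_0/d\ge f(\gamma)$.
\end{proof}

\begin{cor}\label{CorChain}
If $[u_1\cdots u_D]\ge\gamma>0$, then $r(\{u_1,\dots,u_D\})\ge f(\gamma)$.
\end{cor}

\begin{proof}
Let $V=\{u_1,\dots,u_D\}$ and $U_j=W_j=V^{2^j}$. Then $r(V)\ge r(V)^{2^j}=r(W_j)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropShort}(2)]
Put $L=4D^2$, $\gamma_0=f(2^{-D})$ and $\gamma_{j+1}=f(\gamma_j^L)$. We construct words $z_j$ and sets $V_j$ of at most $D$ nonempty words such that $r(V_j)\ge\gamma_j$, and such that every word of $V_j$ begins with $z_j$ and has length at most $L^j$.

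Let $z_0$ be empty. Let $V_0$ be the set of letters of a word $u$ of length $D$ with $[u]\ge2^{-D}$. Corollary~\ref{CorChain} gives $r(V_0)\ge\gamma_0$.

Given $V_j$, choose a product $u$ of $L$ of its members with $[u]\ge\gamma_j^L$. Some $w_j\in V_j$ occurs in $D+1$ of the odd positions of this product. Cutting just before these occurrences produces $D$ consecutive subwords. Each begins with $w_j$ followed by a member of $V_j$, and hence begins with $z_{j+1}=w_jz_j$. Let $V_{j+1}$ consist of these subwords. Corollary~\ref{CorChain} gives $r(V_{j+1})\ge\gamma_{j+1}$.

Now $[z_d]\ge[V_d]\ge\gamma_d$. Lemma~\ref{LemChain}, with $U_j=\{z_j\}$ and $W_j=\{w_j\}$, gives $j$ with $r(\{w_j\})\ge f(\gamma_d)$. For $k=|w_j|\le L^d$ we obtain
\[
\lambda(w_j)^{1/k}\ge\theta^2f(\gamma_d)^{2/k}\ge f(\gamma_d)^2\rho(S).
\]
Both $L^d$ and $\log(1/f(\gamma_d))$ are at most $2^{O(d^2)}$, and $d\le3n$.
\end{proof}

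\section{Weights and averaging}\label{SecWeights}

A \emph{line} is a two-point subset of $\bdy F_n$. For $c\ne1$, let $\mu_c$ be the sum of the unit masses at the lines $\{gc^{+\infty},gc^{-\infty}\}$, over $g\in F_n/\langle c\rangle$. For a cut $A$, let $i(A,c)$ be the $\mu_c$-mass of the lines split by $A$. If $A=H_e$, this counts the crossings of the orbit of $e$ by the circuit $c$. Since each cut is a Boolean combination of cuts of a Grushko tree, $i(A,c)=O(\ell(c))$ for fixed $A$.

A \emph{weight} is a measure $w=\sum a_c\mu_c$ with $a_c\ge0$ and $\sum a_c\ell(c)<\infty$. Write $w(A)=\sum a_ci(A,c)$. For disjoint cuts $X,Y$, let $L(X,Y)$ be the set of lines joining them, and let $w(X,Y)$ be its mass. Counting line by line gives, for disjoint $X,Y$ and crossing $A,A'$,
\begin{gather}
w(X\cup Y)=w(X)+w(Y)-2w(X,Y),\label{EqUnion}\\
w(A\cap A')+w(A^c\cap A'^c)+2w(A\setminus A',A'\setminus A)=w(A)+w(A').\label{EqCross}
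\end{gather}
For a measure $\nu$ on orbits of cuts, write $i(\nu,c)=\int i(A,c)\,d\nu$.

\begin{lemma}[Averaging]\label{LemAverage}
Let $\mathcal K$ be a union of orbits of cuts such that any two crossing members have a pair of opposite corners in $\mathcal K$. Let $\nu$ be a finitely supported probability measure on orbits in $\mathcal K$. Then there is a probability measure $\nu'$ on orbits in $\mathcal K$, supported on a single free splitting, such that $i(\nu',c)\le i(\nu,c)$ for all $c$.
\end{lemma}

\begin{proof}
Let $\pi_0(A)$ be the number of edges of a fixed Cayley tree whose cuts cross $A$. These are the edges of a hull. So only finitely many orbits have $\pi_0$ below any given bound.

Suppose that $A,A'$ cross and that $Q,Q'$ are opposite corners. If a set $H$ is nested with one of $A,A'$, then it is nested with one of $Q,Q'$. If $H$ is nested with both, then one of its sides lies in a corner, so it is nested with both $Q$ and $Q'$. Hence $\pi_0(Q)+\pi_0(Q')\le\pi_0(A)+\pi_0(A')$. Let $\pi=\pi_0+w_0$, where $w_0$ is a weight with all coefficients positive. Axes are dense among lines, so \eqref{EqCross} gives
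\[
\pi(Q)+\pi(Q')<\pi(A)+\pi(A').
\]

Consider all probability measures $\nu'$ on orbits in $\mathcal K$ with $i(\nu',c)\le i(\nu,c)$ for all $c$. Choose one minimizing $\int\pi\,d\nu'$. It exists by Fatou's lemma, since the finite sublevel sets of $\pi$ make a minimizing sequence tight. If two cuts in its support crossed, possibly in the same orbit, we could move a small mass from them to opposite corners in $\mathcal K$. This would lower the integral, and by \eqref{EqCross} would preserve the constraints. So the support is nested, and Fact~\ref{FactTree} applies.
\end{proof}

\section{Nearly minimal cuts: Proof of Proposition \ref{PropGap}}\label{SecGap}

\paragraph{Standing notation.}
Put $m=3n$ and $J=m(m+10)$. Put $\delta=\delta_*/n$, where $\delta_*>0$ is a sufficiently small absolute constant. Define $\theta=1+\epsilon_0$ by
\[
m(\theta^{J+1}-1)=m^{-J}\delta.
\]
Let $S$ be as in the proposition, and suppose for a contradiction that $\F\sqsubset\{[F_n]\}$ is not one-edge. A conjugacy class is \emph{simple} if it is nonperipheral and is elliptic in some free splitting.

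\paragraph{Strategy and outline.}
We construct a weight from simple classes for which some cut stays nearly minimal under all short words. A largest free splitting made of such cuts either has a periodic edge or looks like the dual tree of a triangulated surface. In the second case the boundary of the surface is invariant, and the weight follows it closely. This contradicts either irreducibility or simplicity.

\subsection{A minimax weight}

\begin{step}\label{StepWeight}
There are a weight $w$ supported on simple classes and an embedded cut $A_*$ such that $w(A)\ge1$ for all cuts $A$, and $w(u^{-1}A_*)\le1+m^{-J}\delta$ for all $u\in S^{\le J}$.
\end{step}

The support of $\F$ together with all simple classes is invariant. It differs from $\F$, because no one-edge splitting is a Grushko tree. So it is $\{[F_n]\}$, and a finite set $\mathcal C$ of simple classes already has this property. Each free splitting therefore has a hyperbolic class in $\mathcal C$. By Lemma~\ref{LemAverage}, applied to the family of all cuts, $\sum_{c\in\mathcal C}i(A,c)\ge1$ for every cut $A$.

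Let $I$ be the set of pairs $(u,c)$, where $u$ is a word in $S$ and $c\in\mathcal C$. For each finitely supported probability measure $\nu$ on orbits of cuts, put
\[
v_\nu(u,c)=\theta^{-|u|}\,i(\nu,uc).
\]
Since $\rho(S)<\theta$, these functions form a convex subset of $c_0(I)$. Its distance $\alpha$ from $0$ is at least $1/|\mathcal C|$. By the Hahn--Banach theorem there is a unit vector $a\in\ell^1(I)$ with $\langle a,v_\nu\rangle\ge\alpha$ for all $\nu$. We may replace $a$ by $|a|$. Then
\[
w=\alpha^{-1}\sum_{(u,c)\in I}a(u,c)\,\theta^{-|u|}\mu_{uc}
\]
is a weight, and $w(A)\ge1$ for all cuts $A$.

Choose $\nu$ with $\|v_\nu\|_\infty\le\theta\alpha$. By Lemma~\ref{LemAverage} we may take it supported on a free splitting. For every word $u$,
\[
\int w(u^{-1}A)\,d\nu=\alpha^{-1}\theta^{|u|}\sum_{(u',c)}a(u',c)\,v_\nu(uu',c)\le\theta^{|u|+1}.
\]
Let $A_*$ represent an atom of mass at least $1/m$. As $w\ge1$, we get $w(u^{-1}A_*)-1\le m(\theta^{|u|+1}-1)$. This completes Step~\ref{StepWeight}.

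\medskip
For $0\le j\le J$, let $\D_j$ be the set of cuts $A$ such that
\[
w(u^{-1}A)\le1+m^{j-J}\delta\qquad\text{for all }u\in S^{\le J-j}.
\]
This is a union of orbits, and $A_*\in\D_0$. Since $w\ge1$, the family $\D_{j+1}$ contains:
\begin{itemize}
\item $\D_j$ and $s^{-1}\D_j$, for $s\in S$;
\item the corners of any two crossing members of $\D_j$, by \eqref{EqCross};
\item a heaviest atom of the measure given by Lemma~\ref{LemAverage} for a point mass in $\D_j$.
\end{itemize}

We write $x\approx y$ if $|x-y|$ is at most an absolute constant times $\delta$. For sets of lines, $\approx$ means that the symmetric difference has mass $\approx0$. A cut is \emph{nearly minimal} if $w(A)\approx1$. The implied constants will grow only a fixed number of times. From \eqref{EqUnion} and \eqref{EqCross} we have:
\begin{description}
\item[(Corners)] If two nearly minimal cuts cross, then the lines joining two opposite corners have mass $\approx0$, and the lines joining two adjacent corners have mass $\approx\frac12$.
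\item[(At most two)] A nearly minimal cut cannot cross three pairwise disjoint nearly minimal cuts.
\end{description}
For the second property, such a cut would split lines of mass $\approx\frac12$ inside each of the three.

\subsection{A maximal free splitting}

Let $r_j$ be the largest number of edge orbits of a free splitting whose cuts lie in $\D_j$. This sequence is nondecreasing, with $1\le r_j\le m-3$. So $r_j=r_{j+m+10}$ for some $j\le J-m-10$. Fix a splitting $T$ realizing $r_j$.

For $k\ge j$, let $I_k$ be the set of orbits of cuts of $T$ that cross no embedded member of $\D_k$. These sets decrease, so we may fix $j\le k\le j+m$ with $I_k=I_{k+1}$. By Fact~\ref{FactTree} we have:
\begin{description}
\item[(Maximality)] An embedded member of $\D_{k+10}$ that crosses no cut of $T$ is a cut of $T$.
\end{description}
The same holds with $s^{-1}T$ in place of $T$, for each $s\in S$.

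\begin{step}\label{StepCrossed}
Every cut of $T$ crosses an embedded member of $\D_k$.
\end{step}

Let $X$ represent an orbit in $I_{k+1}$, and let $s\in S$. Then $X$ crosses no cut of $s^{-1}T$, so it is a cut of $s^{-1}T$. Thus $sX$ is a cut of $T$. It crosses no embedded $A\in\D_k$, since $s^{-1}A\in\D_{k+1}$. Hence $sI_{k+1}\subset I_k=I_{k+1}$, and $\langle S\rangle$ permutes this finite set. If it were nonempty, some one-edge splitting $\Sigma$ would have finite orbit. Fact~\ref{FactPeriodic} and irreducibility would give $\F(\Sigma)=\F$, contrary to assumption. This completes Step~\ref{StepCrossed}.

\medskip
Say that a cut is \emph{at} a vertex $v$ of $T$ if it splits no $H_e$ with $e$ starting at $v$. Such a cut crosses no cut of $T$. Cuts at distinct vertices $v,v'$ are nested, because $H_e\cup H_{e'}=\bdy F_n$ when $e$ points from $v$ toward $v'$ and $e'$ points from $v'$ toward $v$.

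\begin{step}\label{StepGrushko}
$T$ is a Grushko tree.
\end{step}

Suppose that $A\in\D_{k+1}$ splits $\bdy G_v$. For $e$ starting at $v$, either $H_e$ crosses $A$ or it lies in one side of $A$. By (At most two), at most two of them cross $A$. Adjoining these to $A$ one at a time gives a cut $A'\in\D_{k+3}$ that is at $v$ and splits $\bdy G_v$.

Let $\mathcal K$ consist of the cuts which, for some vertex $v'$, are at $v'$ and split $\bdy G_{v'}$. Two crossing members have the same vertex $v'$. Some two opposite corners both meet $\bdy G_{v'}$, and so belong to $\mathcal K$. Lemma~\ref{LemAverage} applied to $A'$ therefore gives an embedded cut in $\mathcal K\cap\D_{k+4}$. This contradicts (Maximality).

In particular no cut of $s^{-1}T$ splits any $\bdy G_v$, so $\F(T)\sqsubset s^{-1}\F(T)$. Equality holds because chains have bounded length. By irreducibility $\F(T)=\F$, completing Step~\ref{StepGrushko}.

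\subsection{Heavy turns}

A \emph{turn} is a pair $\tau=\{e,f\}$ of distinct oriented edges with the same initial vertex. Call it \emph{heavy} if $H_e\cup H_f\in\D_{k+2}$. By \eqref{EqUnion}, the set $L_\tau=L(H_e,H_f)$ then has mass $\approx\frac12$. Hence each oriented edge lies in at most two heavy turns.

\begin{step}\label{StepTurns}
At each vertex $v$, the graph formed by the outgoing edges and the heavy turns is a triangle if $G_v$ is trivial, and a disjoint union of bi-infinite paths otherwise.
\end{step}

At a trivalent vertex all three turns are heavy. Suppose that $v$ is not trivalent. We first make an observation. Let $U\in\D_{k+2}$ be a union of sets $H_f$ at $v$ belonging to distinct $G_v$-orbits. Its $G_v$-translates are disjoint, and its other translates are at other vertices. So $U$ is embedded, and by (Maximality) it is a cut of $T$. Therefore
\begin{equation}\label{EqSingle}
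\text{$U$ or $U^c$ is a single set $H_f$ with $f$ starting at $v$.}
\end{equation}

Let $e$ start at $v$, and choose an embedded $A\in\D_k$ crossing $H_e$. By Step~\ref{StepGrushko} we may assume that $A$ misses $\bdy G_v$. For $1\ne g\in G_v$ the nested cuts $A$ and $gA$ are disjoint. Indeed both miss $\bdy G_v$, and an inclusion between them would put a fixed point of $g$ in $A$.

At most one other edge $e'$ starting at $v$ has $H_{e'}$ crossing $A$. If there is none, put $H_{e'}=\emptyset$. The set $P=A\setminus(H_e\cup H_{e'})$ is a union of sets $H_f$ at $v$.

Suppose that $P\ne\emptyset$. Then $A\setminus H_{e'}\in\D_{k+1}$ crosses $H_e$, so $P$ and $P\cup H_e$ lie in $\D_{k+2}$. The edges making up $P\cup H_e$ lie in distinct $G_v$-orbits, since the $G_v$-translates of $A$ are disjoint. By \eqref{EqSingle}, the complement of $P\cup H_e$ is a single $H_f$. By \eqref{EqSingle} again, so is $P$. This makes $v$ trivalent, a contradiction.

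So $P=\emptyset$ and $e'$ exists. The cut $A\cup H_e\in\D_{k+1}$ crosses $H_{e'}$, and their union is $H_e\cup H_{e'}$. Thus $\{e,e'\}$ is heavy. Since $v$ is not trivalent, \eqref{EqSingle} forces $e'=ge$ with $1\ne g\in G_v$. The component of $e$ is then the path with vertices $g^ie$, $i\in\Z$. This completes Step~\ref{StepTurns}.

\begin{lemma}\label{LemColour}
Let $\tau=\{e,f\}$ be heavy, let $R=(H_e\cup H_f)^c$, and let $A$ be a nearly minimal cut crossing $H_e$. There is a side $A'$ of $A$ such that $H_f\subset A'$ or $R\cap A'=\emptyset$. For any such side,
\[
L_\tau\approx L(A'\cap H_e,\ A'\setminus H_e).
\]
In particular $A'$ is unique. We call it the \emph{colour} of $\tau$.
\end{lemma}

\begin{proof}
By (At most two), one of $H_f$ and $R$ is nested with $A$. It lies in one side of $A$, since both sides meet $H_e$. So $A'$ exists. Both displayed sets have mass $\approx\frac12$. If $R\cap A'=\emptyset$, the second is contained in the first. If $H_f\subset A'$, the first is contained in the second except for lines joining opposite corners, and (Corners) applies.
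\end{proof}

For each edge choose a crossing cut in $\D_k$. The two heavy turns containing the edge at one endpoint have disjoint sets of lines, so they have different colours. \emph{Match} each with the heavy turn of the same colour at the other endpoint. Matched turns are characterized by $L_\tau\approx L_{\tau'}$, so the matching is $F_n$-equivariant.

For $s\in S$, the weight $w_s(A)=w(s^{-1}A)$ is also at least $1$ on all cuts, and all members of $\D_{k+2}$ are nearly minimal for it. Colours are defined by inclusions alone. So matched turns satisfy $L_\tau\approx L_{\tau'}$ for $w_s$ as well.

\subsection{Boundary lines}

A \emph{boundary line} is a bi-infinite path in $T$ whose turns are heavy and whose consecutive turns are matched. Each heavy turn lies on exactly one boundary line, and each edge on exactly two. There are at most $2m$ orbits of heavy turns. So there are finitely many orbits of boundary lines, and each boundary line is the axis of a nonperipheral element translating by at most $4m$ edges.

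Let $b(A)$ be the number of boundary lines split by a cut $A$. A turn is \emph{separating} for $A$ if it can be written $\{e,f\}$ with $H_e\subset A$ and $H_f\subset A^c$. The first assertion below is a version of Whitehead's cut vertex lemma.

\begin{step}\label{StepCount}
Every cut $A$ has a separating heavy turn. If $A$ is nearly minimal then $b(A)=2$.
\end{step}

Let $v$ be a leaf of a hull of $A$, or its only vertex. Let $e$ be the hull edge starting at $v$, if there is one. Every other $H_f$ at $v$ lies in one side of $A$, and $A$ splits $H_e^c$ when $e$ exists. If $v$ is trivalent, two edges other than $e$ lie on opposite sides, as required. Otherwise we may assume that $A$ misses $\bdy G_v$. Then $A$ contains $H_f$ for at least one edge $f\ne e$ at $v$, and by compactness for only finitely many. The path of heavy turns through $f$ first leaves this finite set at two distinct edges, one in each direction. At most one of them is $e$, so we obtain a separating heavy turn.

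Thus $b(A)\ge1$. The cuts of $T$ are nested, so every Boolean combination of them is a symmetric difference of them. Since $b(H_e)=2$, it follows that $b(A)$ is even, and so $b(A)\ge2$.

Now let $A$ be nearly minimal. We may assume that it is not a cut of $T$. Then no line takes two separating turns, for an edge between them would have $A$ as one of its sides. The sets $L_\tau$ of the separating heavy turns are therefore disjoint, and they consist of lines split by $A$. So there are at most two such turns. It remains to find one on each boundary line $\beta$ split by $A$.

List the edges $e_i$ of $\beta$, oriented from the end in $A$ to the end in $A^c$. Let $p$ be the last index with $H_{\bar e_p}\subset A$, and let $q$ be the first with $H_{e_q}\subset A^c$. Then $p<q$, and $H_{e_i}$ crosses $A$ for $p<i<q$. Suppose that $q>p+1$. Lemma~\ref{LemColour} applies to each turn $\tau_i=\{\bar e_i,e_{i+1}\}$ with $p\le i<q$. It shows that, apart from mass $\approx0$, the lines of $L_{\tau_i}$ have both ends in one side of $A$. Consecutive turns determine the same side, because they are matched. But the side is $A$ for $\tau_p$ and $A^c$ for $\tau_{q-1}$. Hence $q=p+1$ and $\tau_p$ is separating. This completes Step~\ref{StepCount}.

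\begin{step}\label{StepInvariant}
Each $s\in S$ permutes the orbits of boundary lines.
\end{step}

Let $\Phi$ be an automorphism representing $s$. Let $\beta$ be a boundary line with consecutive edges $e_i$, and put $X_i=H_{\bar e_i}$ and $Y_i=H_{e_i}$. For $i'\in\{i+1,i+2\}$ we have $w_s(X_i,Y_{i'})\approx\frac12$. By \eqref{EqUnion}, the cuts $X_i$, $Y_{i'}$ and $X_i\cup Y_{i'}$ are nearly minimal for $w_s$. Their images under $\Phi^{-1}$ are nearly minimal for $w$, and so have $b=2$. By \eqref{EqUnion} for $b$, exactly one boundary line joins $\Phi^{-1}X_i$ to $\Phi^{-1}Y_{i'}$.

The line for $(i,i+2)$ also serves for $(i,i+1)$ and $(i+1,i+2)$. So one boundary line serves for all $i$. Letting $i\to\pm\infty$ identifies it as $\Phi^{-1}\beta$. This completes Step~\ref{StepInvariant}.

\begin{proof}[Proof of Proposition \ref{PropGap}]
Suppose first that there are at least two orbits of boundary lines. Let $c$ generate the stabilizer of one line. Since each edge lies on exactly two boundary lines, the circuit $c$ crosses some edge orbit at most once. Collapse the other edge orbits. Either $c$ becomes elliptic, or $F_n=F'*\langle c\rangle$ where the vertex group $F'$ carries $\F$. In both cases the support of $\F$ and $[c]$ lies strictly between $\F$ and $\{[F_n]\}$. It is invariant by Step~\ref{StepInvariant} and Fact~\ref{FactPeriodic}, contrary to irreducibility.

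So there is one orbit of boundary lines. Then $4m$ consecutive turns of a boundary line represent every orbit of heavy turns. The lines taking all of these turns have $w$-mass at least $\frac12-O(m\delta)$, which is positive. So the axis of some simple class $c$ takes a turn in every orbit of heavy turns. By Step~\ref{StepCount}, $i(A,c)>0$ for every cut $A$. Thus $c$ is elliptic in no free splitting, a contradiction.
\end{proof}

\section{Free semigroups: Proof of Theorem \ref{ThmGrowth}}\label{SecGrowth}

In this section $\F=\emptyset$, and ``bounded'' and ``short'' refer to bounds depending only on $n$. Theorem~\ref{ThmMain} supplies a short exponentially growing element. The following known results then allow a ping-pong argument like that of \cite{Ma1}. Let $\FS(B)$ denote the free splitting complex of a free group $B$ of rank at least two.

\begin{fact}\label{FactTools}\quad
\begin{enumerate}
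\item \cite[Theorems 1.1 and 1.3]{Gu2} In $\IA$, roots are unique, and the normalizer of an abelian subgroup equals its centralizer.
\item \cite[Theorem 1.1 and Proposition 3.5]{BFH2} A finitely generated polynomially growing subgroup of $\IA$ embeds in the group of upper triangular homotopy equivalences, rel vertices, of a graph with boundedly many edges $E_i$. Such maps have the form $E_i\mapsto v_iE_iu_i$, where $u_i,v_i$ are loops in the earlier edges.
\item \cite[Section 3]{BFH1} An exponentially growing $\phi\in\IA$ has a pair of attracting and repelling laminations $\Lambda^\pm$, whose common support is one free factor $[B]$ of rank at least two. There is a homomorphism $\mathrm{Stab}(\Lambda^+)\to\Z$ that is nonzero on $\phi$.
\item The complex $\FS(B)$ is hyperbolic \cite{HM1}. An element of $\Out(B)$ with a filling lamination has stable translation length at least a positive constant depending only on the rank \cite[Theorem A]{HM3}. Two such elements with different unordered filling pairs have disjoint fixed sets at infinity \cite[Theorem 1.2]{HM2}.
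\item \cite[Proposition 11.1]{BrF} Let $g,h$ be loxodromic isometries of a geodesic hyperbolic space, with different fixed sets at infinity. If their translation lengths exceed a constant depending only on the hyperbolicity constant, then one of the four pairs $\{g^{\pm1},h^{\pm1}\}$ freely generates a free semigroup.
\item \cite[Main Theorem]{BF} For $n\ge3$, the conjugacy classes of proper free factors of rank at least two have a finite equivariant colouring. For distinct $B,C$ of one colour there is an equivariant projection $\pi_B(C)\subset\FS(B)$ of diameter at most $\xi=\xi(n)$. Put $d_B(C,C')=\mathrm{diam}(\pi_B(C)\cup\pi_B(C'))$. For distinct $B,B',C$ of one colour, at most one of $d_B(B',C)$ and $d_{B'}(B,C)$ exceeds $\xi$.
\end{enumerate}
\end{fact}

The lower bound from \cite{HM3} is cited from a preprint, and it is not used for Theorems~\ref{ThmMain} and~\ref{ThmJoint}. By uniqueness of roots, two elements of $\IA$ commute as soon as nonzero powers of them commute.

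\begin{lemma}\label{LemDerived}
If $a,b\in\IA$ do not commute, then the commutator subgroup of $\langle a,b\rangle$ contains two noncommuting short words in $a^{\pm1},b^{\pm1}$.
\end{lemma}

\begin{proof}
Let $P_j$ be generated by the conjugates of $[a,b]$ by words of length at most $j$. It suffices to show that $P_{2n}$ is nonabelian. Suppose otherwise. Free abelian subgroups of $\Out(F_n)$ have rank at most $2n-3$ \cite{CV}. So $P_j$ has finite index in $P_{j+1}$ for some $j<2n$. The elements of $\IA$ with a nonzero power in $P_j$ then form an abelian group normalized by $a$ and $b$. By Fact~\ref{FactTools}(1), $[a,b]$ commutes with $a$ and $b$. Now $b$ normalizes the abelian group $\langle a,[a,b]\rangle$, so $b$ commutes with $a$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmGrowth}]
Intersect $\langle S\rangle$ with the subgroup of $\IA$ preserving each colour of Fact~\ref{FactTools}(6). The intersection has bounded index, so it is nonabelian and is generated by short words. Choose two of these, $a$ and $b$, that do not commute. Then $a^2$ and $b^2$ do not commute. Lemma~\ref{LemDerived} gives noncommuting short words $c,c'$ in the commutator subgroup of $\langle a^2,b^2\rangle$. Let $Q=\langle c,c'\rangle$.

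\smallskip
\textbf{Case 1: $Q$ is polynomially growing.}
Use Fact~\ref{FactTools}(2). On the subgroup fixing $E_1,\dots,E_{i-1}$, the loops $u_i$ and $\bar v_i$ define homomorphisms to free groups. Hence there is a series $Q=Q_0\triangleright Q_1\triangleright\dots\triangleright Q_l=1$ of bounded length with free quotients. Consider a short noncommuting pair in $Q_i$. If its images in $Q_i/Q_{i+1}$ do not commute, then it freely generates a free group. Otherwise Lemma~\ref{LemDerived} gives a short noncommuting pair in $Q_{i+1}$. Since $Q_l$ is trivial, the first alternative occurs for some $i$.

\smallskip
\textbf{Case 2: $Q$ is not polynomially growing.}
By Theorem~\ref{ThmMain}, some short $\phi\in Q$ grows exponentially. Take $\Lambda^\pm$ and $B$ from Fact~\ref{FactTools}(3). If $a$ and $b$ both preserved $\{\Lambda^+,\Lambda^-\}$, then $\phi$ would lie in the commutator subgroup of $\mathrm{Stab}(\Lambda^+)$, which is impossible. So some $s\in\{a,b\}$ moves this pair. Put $\psi=s\phi s^{-1}$ and $[B']=s[B]$. By Fact~\ref{FactTools}(4), $\phi$ acts on $\FS(B)$ and $\psi$ acts on $\FS(B')$ with stable translation length at least some $\tau=\tau(n)>0$.

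If $[B']=[B]$, then Fact~\ref{FactTools}(4) and (5) show that bounded nonzero powers of $\phi$ and $\psi$ freely generate a free semigroup.

If $[B']\ne[B]$, consider the other free factors $C$ of their common colour. Put
\[
X=\{C:d_B(B',C)>\xi\},\qquad X'=\{C:d_{B'}(B,C)>\xi\}.
\]
These sets are disjoint. For $C\in X'\cup\{B'\}$ we have $d_B(B',C)\le\xi$, and so $d_B(B',\phi^kC)\ge|k|\tau-\xi$. Thus $\phi^k(X'\cup\{B'\})\subset X$ whenever $|k|>2\xi/\tau$, and symmetrically for $\psi$. By the ping-pong lemma, bounded powers of $\phi$ and $\psi$ freely generate a free group.
\end{proof}

\end{document}
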